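\documentclass{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\cay}{\widetilde{X}}
\newcommand{\Ed}{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\fr}{\operatorname{fr}}
\newcommand{\Odr}{Odrzyg\'o\'zd\'z}
\numberwithin{equation}{section}

\title[The sharp threshold for cubulation in the square model]{The sharp threshold for cubulating random groups in the square model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a random group in the square model acts properly and cocompactly on a CAT(0) cube complex at every density $<\frac38$, and that it has Property (T) at every density $>\frac38$. Thus $\frac38$ is the sharp threshold for cubulation, for the Haagerup property and for Property (T). Previously, cubulation was known below $\frac13$ and Property (T) above $\frac5{12}$.
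\end{abstract}

\maketitle

\section{Introduction}

The square model, due to \Odr\ \cite{Odr16}, is a model of random groups in which all relators have length four and the number of generators grows.

\begin{defi}[square model]
Fix $d\in(0,1)$. Let $R$ be a uniformly random set of $\lfloor(2n-1)^{4d}\rfloor$ cyclically reduced words of length $4$ in the generators $a_1,\dots,a_n$ and their inverses. Then $G=\langle a_1,\dots,a_n\mid R\rangle$ is a \textit{random group in the square model at density $d$}. An event holds \textit{with overwhelming probability} (w.o.p.) if its probability tends to $1$ as $n\to\infty$.
\end{defi}

It is known that w.o.p. the group $G$:
\begin{itemize}
\item is finite for $d>\frac12$, and infinite and hyperbolic for $d<\frac12$ \cite{Odr16},
\item acts properly and cocompactly on a CAT(0) cube complex for $d<\frac3{10}$ (\Odr\ \cite{Odr18}), and in fact for $d<\frac13$ (Duong \cite{Duo17}),
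\item does not have Property (T) for $d<\frac38$ (\Odr\ \cite{Odr19}),
\item has Property (T) for $d>\frac5{12}$ (Orlef and \Odr\ \cite{OO26}).
\end{itemize}

We close the gap between $\frac13$ and $\frac5{12}$ from both sides.

\begin{theo}\label{T:cub}
At every density $d<\frac38$, a random group in the square model w.o.p. acts properly and cocompactly on a CAT(0) cube complex.
\end{theo}

\begin{theo}\label{T:T}
At every density $d>\frac38$, a random group in the square model w.o.p. has Property \emph{(T)}.
\end{theo}

\begin{cor}
For $d<\frac38$ the group $G$ is w.o.p. virtually special, linear over $\mathbb Z$ and residually finite, and it has the Haagerup property. For $\frac38<d<\frac12$, w.o.p. $G$ does not have the Haagerup property and has no proper action on a CAT(0) cube complex.
\end{cor}

\begin{proof}
Cubulated hyperbolic groups are virtually special \cite{Ago13}, hence linear over $\mathbb Z$ and residually finite \cite{HW08}. The Haagerup property follows from the action on the walls of the cube complex, see \cite{CMV04}. An infinite group with Property (T) does not have the Haagerup property, and its actions on CAT(0) cube complexes have bounded orbits \cite{CMV04}.
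\end{proof}

In particular the Haagerup property and Property (T) have the same threshold. This settles the square model analogue of a question raised for the Gromov model in \cite[IV.c]{Oll05}. We make no claim about the critical density $d=\frac38$.

The proof of Theorem \ref{T:cub} starts from the hypergraphs of Ollivier and Wise \cite{OW11}. In \cite{MP15,Odr18,Odr19} these are bent at certain small configurations of $2$-cells, so that they become embedded walls. We also bend hypergraphs, but we neither classify configurations nor remove self-intersections. Instead we prove that hypergraphs are quasi-isometrically embedded trees with disjoint limit sets, and that these two coarse properties already imply cubulation (Theorem \ref{T:crit}). A separate wall is built for each bi-infinite geodesic, and the criterion of Bergeron and Wise \cite{BW12} finishes the proof.

The proof of Theorem \ref{T:T} uses harmonic cocycles \cite{Sha00} and the sum of inner products over the four corners of a relator, as does Oppenheim's determination of the threshold in the Gromov model \cite{Opp26}. In our setting that sum only shows that most squares are mapped close to parallelograms. The new step is to show that exceptional squares force the existence of many more exceptional squares, so that there can be none. The triangular presentations of \cite{OO26} are not used.

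\subsection*{Organization} Section \ref{S:iso} contains an isoperimetric inequality for cycles running along hypergraphs. We apply it in Section \ref{S:hyp} to describe the coarse geometry of hypergraphs. Walls are constructed in Section \ref{S:walls}. Section \ref{S:T} proves Theorem \ref{T:T} and can be read independently.

\section{Isoperimetric inequality for cycles of midlines}\label{S:iso}

Let $\cay$ be the Cayley complex of $G$, that is, the universal cover of the presentation complex. The group $G$ acts freely on its cells. We call the $2$-cells \textit{squares}. In this section and the next one we fix $d<\frac38$ and put
$$\varepsilon=\tfrac32-4d>0.$$

\begin{defi}
A \textit{midline} is a segment in a square joining the midpoints of two opposite sides. Let $\cay'$ be the subdivision of $\cay$ along all midlines. In $\cay'$ every square of $\cay$ is divided into four \textit{quarters}, and every edge of $\cay$ into two \textit{half-edges}.
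\end{defi}

Our aim is the following statement, which says that a cycle cannot consist almost entirely of midlines. Chains have coefficients in $\mathbb Z/2\mathbb Z$.

\begin{theo}\label{T:iso}
For every $M$ the following holds w.o.p. If a $1$-cycle in $\cay'$ is the sum of $p$ distinct midlines and $h$ distinct half-edges, and $3p+h\le M$, then $h\ge\varepsilon p$.
\end{theo}

We need two ingredients. The first is the square model version of Ollivier's isoperimetric inequality \cite{Oll07}.

\begin{theo}[{\cite[Section 3]{Odr16}}]\label{T:planar}
For $d<\frac12$ and $\varepsilon'>0$, w.o.p. every reduced van Kampen diagram $\Delta$ satisfies $|\partial\Delta|\ge4(1-2d-\varepsilon')|\Delta|$, where $|\Delta|$ is the number of faces.
\end{theo}

For $d<\frac38$ we have $4(1-2d)>1$, so w.o.p.
\begin{equation}\label{E:area}
\text{every closed edge-path of length $k$ in $\cay$ has area at most $k$.}
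\end{equation}

The second ingredient is a form of the local non-planar inequality of \cite[Section 2.1]{Odr18}. We include a short proof.

\begin{lem}\label{L:local}
For every $M$, w.o.p. the squares in any set $Y$ of at most $M$ squares of $\cay$ have at least $(4-4d)|Y|=(\frac52+\varepsilon)|Y|$ distinct edges.
\end{lem}

\begin{proof}
For fixed $j$ and $k$ there are $O(n^j)$ sets of $k$ words of length $4$ which together involve at most $j$ generators. Each is contained in $R$ with probability $O(n^{(4d-4)k})$. Hence w.o.p. any $k\le M$ relators involve at least $(4-4d)k$ generators.

For $t\ge1$ let $R^{t}$ be the set of relators that label at least $t$ squares of $Y$, and let $S^{t}$ be the set of generators involved in $R^{t}$. Distinct lifts of one $2$-cell of the presentation complex have distinct edges in any given position, because $G$ acts freely on edges. So every generator in $S^{t}$ labels at least $t$ edges of $Y$. The number of edges is therefore at least
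$$\sum_t|S^{t}|\ge(4-4d)\sum_t|R^{t}|=(4-4d)|Y|.\qedhere$$
\end{proof}

The next argument is a homological version of the count of external edges of collared diagrams in \cite{OW11,Odr18,Odr19}. Working with chains removes the need for planar or reduced diagrams.

\begin{proof}[Proof of Theorem \ref{T:iso}]
Let $z$ be the cycle. By adding the boundary of a half of a square we can replace a midline with four half-edges. Doing this $p$ times gives a cycle in $\cay^{(1)}$ with at most $2p+\frac h2$ edges. It is a union of edge-disjoint closed paths, which we fill using \eqref{E:area}. Thus $z=\partial C$ for a set $C$ of quarters, and the set $Y$ of squares containing a quarter from $C$ has at most $3p+h\le M$ elements.

Two adjacent quarters of a square have different coefficients in $C$ if and only if the midline between them occurs in $z$. So every midline of $z$ lies in a square of $Y$, which gives $p\le2|Y|$. Moreover, for $Q\in Y$ there are three possibilities:
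\begin{itemize}
\item no midline of $Q$ occurs in $z$, and all four quarters of $Q$ are in $C$;
\item one midline occurs, and $C$ contains the two quarters on one side of it;
\item both midlines occur, and $C$ contains two diagonally opposite quarters.
\end{itemize}
Call a side of $Q$ \textit{bare} if neither of the two quarters of $Q$ along it is in $C$. In each case $Q$ has at most one bare side.

Call an edge \textit{external} if it occurs exactly once as a side of a square of $Y$. If an external edge is not a bare side, then one of its halves occurs in $\partial C=z$. Hence there are at most $|Y|+h$ external edges. If $E$ is the number of edges of $Y$, counting sides and using Lemma \ref{L:local} gives
$$(5+2\varepsilon)|Y|\le2E\le4|Y|+(|Y|+h).$$
Therefore $h\ge2\varepsilon|Y|\ge\varepsilon p$.
\end{proof}

\section{Hypergraphs are quasi-isometrically embedded trees}\label{S:hyp}

Let $\Ed$ be the set of edges of $\cay$. We identify edges with their midpoints, and write $\dist$ for the path metric of $\cay^{(1)}$.

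\begin{defi}[hypergraph, {\cite[Definition 2.1]{OW11}}]
Let $\Gamma$ be the abstract graph whose vertex set is $\Ed$ and whose edges are the midlines. A \textit{hypergraph} is a connected component of $\Gamma$. We use the same symbol for a hypergraph and for its vertex set.
\end{defi}

Distinct hypergraphs are disjoint subsets of $\Ed$. A hypergraph may contain both midlines of a square, but their crossing point is not a vertex of $\Gamma$.

\begin{theo}\label{T:hyp}
For $d<\frac38$, w.o.p. $G$ is hyperbolic and:
\begin{enumerate}
\item[(H1)] there is $\lambda$ such that the vertices of any immersed path in $\Gamma$ form a $(\lambda,\lambda)$-quasigeodesic in $\cay^{(1)}$; in particular all hypergraphs are trees;
\item[(H2)] distinct hypergraphs have disjoint limit sets in $\partial G$.
\end{enumerate}
\end{theo}

\begin{proof}
By \eqref{E:area} the graph $\cay^{(1)}$ is $\delta$-hyperbolic. The constant $\delta$ depends only on the isoperimetric constant and on the length of the relators (see \cite[Theorem III.H.2.9]{BH99} and its proof), so it does not depend on $n$. We apply Theorem \ref{T:iso} with $M$ large. All conditions imposed on $M$ below depend only on $\varepsilon$ and $\delta$.

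(H1) The case $h=0$ shows that $\Gamma$ has no embedded cycle of length at most $M/3$. So an immersed path in $\Gamma$ of length $p\le M/7$ consists of distinct midlines. Its ends $e,e'$ satisfy $\dist(e,e')\le2p$. Closing the path with a geodesic of $\cay^{(1)}$ gives a cycle with $h=2\dist(e,e')\le4p$. Hence
$$\tfrac\varepsilon2\,p\le\dist(e,e')\le2p.$$
In a $\delta$-hyperbolic space, a path whose subpaths up to a sufficiently large length are quasigeodesics with given constants is a global quasigeodesic. The required length and the new constants depend only on $\delta$ and the given constants \cite[Chapter 3, Theorem 1.4]{CDP90}. This gives $\lambda=\lambda(\varepsilon,\delta)$ once $M$ is large. A cycle in $\Gamma$ would give an infinite immersed path with bounded image, so $\Gamma$ is a forest.

(H2) Suppose that $H\ne H'$ have a common limit point. Both are locally finite trees, so by (H1) they contain rays converging to this point. By the stability of quasigeodesics there is $\sigma=\sigma(\lambda,\delta)$ such that a tail of the first ray lies within distance $\sigma$ of the second. In this tail take a subpath of length $p_0=\lfloor4\sigma/\varepsilon\rfloor+1$, and join its ends to vertices of the second ray by geodesics of length at most $\sigma$. The part of the second ray between these vertices has length at most $\lambda(2p_0+2\sigma+\lambda)$.

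The sum of the four paths is a cycle. No midlines cancel, since $H\neq H'$. So the cycle has $p\ge p_0$ and $h\le4\sigma<\varepsilon p$, while $3p+h$ is bounded in terms of $\varepsilon$ and $\delta$. For large $M$ this contradicts Theorem \ref{T:iso}.
\end{proof}

\section{Proper action on a CAT(0) cube complex}\label{S:walls}

This section involves no probability. Its purpose is to prove

\begin{theo}\label{T:crit}
Let $G$ be a hyperbolic group given by a finite presentation with relators of length four. If its Cayley complex satisfies \emph{(H1)} and \emph{(H2)}, then $G$ acts properly and cocompactly on a CAT(0) cube complex.
\end{theo}

\begin{proof}[Proof of Theorem \ref{T:cub}]
Combine Theorems \ref{T:hyp} and \ref{T:crit}.
\end{proof}

We write $\Lambda(\cdot)\subset\partial G$ for limit sets. A subgroup $L$ has \textit{codimension one} if the complement of some bounded neighbourhood of $L$ in the Cayley graph has at least two components that lie in no bounded neighbourhood of $L$. We use the following case of the boundary criterion for cubulation.

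\begin{theo}[{\cite[Theorem 1.4]{BW12}}]\label{T:BW}
Let $G$ be hyperbolic. Suppose that for all distinct $\xi_-,\xi_+\in\partial G$ there is a quasiconvex subgroup $L$ of codimension one such that $\partial G\setminus\Lambda(L)$ is a disjoint union of two $L$-invariant open sets, one containing $\xi_-$ and the other $\xi_+$. Then $G$ acts properly and cocompactly on a CAT(0) cube complex.
\end{theo}

\begin{defi}
The \textit{frontier} $\fr(U)$ of a set $U\subset\Ed$ is the set of midlines with exactly one end in $U$. We call $U$ a \textit{cut} if every square contains an even number of midlines of $\fr(U)$.
\end{defi}

Equivalently, every square has an even number of sides in $U$, so that $U$ is a cocycle modulo $2$. Since $\cay$ is simply connected, the cuts are exactly the sets of all edges joining a set of vertices $A$ to its complement. The cut determines $A$ up to complementation.

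Closures will be taken in the compact metrizable space $\Ed\cup\partial G$, in which the points of $\Ed$ are isolated. For the rest of the section we assume (H1) and (H2), and fix distinct $\xi_\pm\in\partial G$ and a geodesic $\gamma=(v_t)_{t\in\mathbb Z}$ in $\cay^{(1)}$ joining them. Let $\overline\gamma$ consist of the edges of $\gamma$ and the points $\xi_\pm$. Let $e_0$ be the edge of $\gamma$ from $v_0$ to $v_1$.

\subsection{Cutting a geodesic}

We first cut $\gamma$ by a finite set of edges, and then prolong every loose end along a hypergraph, in a direction leading away from $\gamma$.

\begin{lem}\label{L:cut}
There is a cut $U$ which meets finitely many hypergraphs, has finite frontier, and satisfies $\overline U\cap\overline\gamma=\{e_0\}$.
\end{lem}

\begin{proof}
By (H1) and the stability of quasigeodesics, there is $\rho$ such that any finite or infinite immersed path in $\Gamma$ with both ends in $\overline\gamma$ stays within distance $\rho$ of $\gamma$. Removing a midline $\mu$ from its hypergraph leaves two subtrees. We call their vertex sets the \textit{branches} of $\mu$; each has frontier $\{\mu\}$. If the closures of both branches meet $\overline\gamma$, then $\mu$ lies on an immersed path with both ends in $\overline\gamma$. Consequently, if an end of $\mu$ is at distance greater than $\rho$ from $\gamma$, then $\mu$ has a branch whose closure misses $\overline\gamma$.

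Put $\gamma_+=\{v_t:t\ge1\}$ and $\gamma_-=\{v_t:t\le0\}$. Let $V$ be the cut defined by the vertex set $\{v:\dist(v,\gamma_+)<\dist(v,\gamma_-)\}$, and let $U_0$ be the set of edges of $V$ within distance $\rho$ of $\gamma$. The only edge of $\gamma$ in $U_0$ is $e_0$. For an endpoint of an edge of $U_0$ the distances to $\gamma_+$ and $\gamma_-$ differ by at most $2$, so both are at most $\rho+3$. As $\gamma$ is a geodesic, such a vertex is at bounded distance from $v_0$. Thus $U_0$ is finite.

Let $Q$ be one of the finitely many squares with an odd number of sides in $U_0$. Since $V$ is a cut, some side of $Q$ lies in $V\setminus U_0$, hence at distance greater than $\rho$ from $\gamma$. The midline $\mu_Q$ of $Q$ ending at that side has a branch $B_Q$ whose closure misses $\overline\gamma$. Using addition modulo $2$, define
$$U=U_0+\sum_QB_Q.$$
Then $\fr(U)=\fr(U_0)+\sum_Q\{\mu_Q\}$ is finite and has an even number of midlines in every square. The other two properties hold by construction.
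\end{proof}

\subsection{From a cut to a wall}

The cut $U$ need not have a cocompact stabilizer. We correct this by repeating its finitely many bends periodically, far away from $\gamma$. The group of periods comes from a ping-pong argument of the kind used in \cite{Git99}.

\begin{prop}\label{P:wall}
There are a cut $W$ with $\overline W\cap\overline\gamma=\{e_0\}$ and a quasiconvex subgroup of $G$ which preserves $W$ and has finitely many orbits in it.
\end{prop}

\begin{proof}
Let $U$ be as in Lemma \ref{L:cut}, and let $H_1,\dots,H_q$ be the hypergraphs meeting it. Choose nonempty finite sets $F_i\subset H_i$, each spanning a subtree, such that $F=\bigcup F_i$ contains $e_0$ and both ends of every midline of $\fr(U)$.

The stabilizer $P_i$ of $H_i$ acts freely on the tree $H_i$. The action is cocompact, because $\Gamma/G$ is finite and an element taking one vertex of $H_i$ to another preserves $H_i$. So $P_i$ is a finitely generated free group, possibly trivial. By (H1) it is undistorted in $G$, and $\Lambda(P_i)=\Lambda(H_i)$.

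\smallskip
\textit{Step 1: choice of subgroups.} Let $O$ be a compact neighbourhood of $\overline U$ with $O\cap\overline\gamma=\{e_0\}$. By (H2) the sets $\overline{H_i}$ have pairwise disjoint compact neighbourhoods $O_i$. The compact set
$$C_i=F\cup\bigcup_{j\ne i}O_j$$
misses $\Lambda(P_i)$. Also by (H2), there is $\theta\geq0$ bounding the Gromov products $(k|k')_1$ for all $k\in P_i$ and $k'\in P_j$ with $i\ne j$. Let $\delta$ be a hyperbolicity constant for the Gromov product, and let $|\cdot|$ denote word length in $G$. We claim that all but finitely many $k\in P_i$ satisfy:
\begin{enumerate}[(a)]
\item $kC_i\subset O_i\setminus F$;
\item if $kF_i\subset U$, then $kC_i\subset O$;
\item $|k|>4(\theta+\delta)$.
\end{enumerate}
Indeed, $G$ acts on $\Ed\cup\partial G$ as a convergence group. So any sequence of distinct elements of $P_i$ has a subsequence $(k_t)$ for which there are $\zeta,\zeta'\in\Lambda(P_i)$ with $k_t\to\zeta$ uniformly on compact sets missing $\zeta'$, and in particular on $C_i$. The set $O_i\setminus F$ is a neighbourhood of $\zeta$. If $k_tF_i\subset U$ for all $t$, then $\zeta\in\overline U$, and $O$ is a neighbourhood of $\zeta$ too. Hence neither (a) nor (b) can fail infinitely often. The same is clear for (c).

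Free groups are residually finite, so there are finite index subgroups $K_i\le P_i$ whose nontrivial elements all satisfy (a), (b) and (c). Let $K=\langle K_1,\dots,K_q\rangle$.

\smallskip
\textit{Step 2: $K$ is free and undistorted.} Call a product $g=k_1\cdots k_s$ \textit{reduced} if $s\ge1$, $k_t\in K_{i_t}\setminus\{1\}$ and $i_t\ne i_{t+1}$. If $s\geq2$, repeated use of (a) gives $k_2\cdots k_sC_{i_s}\subset O_{i_2}$. For $j\ne i_1$ we have $O_j\subset C_{i_1}\setminus H_{i_1}$. Hence, for every $s\ge1$,
\begin{equation}\label{E:pp}
gF\subset k_1C_{i_1}\qquad\text{and}\qquad gH_j\subset k_1C_{i_1}\setminus H_{i_1}\quad\text{for }j\ne i_s.
\end{equation}
By (a), the first inclusion gives $gF\cap F=\emptyset$. So $K=K_1*\dots*K_q$ is a finitely generated free group, and the $K$-translates of $F$ are pairwise disjoint. The second inclusion shows that $gH_j$ is none of $H_1,\dots,H_q$. It follows that every hypergraph in
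$$\Omega=K\cdot(H_1\cup\dots\cup H_q)$$
other than $H_1,\dots,H_q$ has a unique expression $gH_j$ with $g$ reduced and $j\ne i_s$.

For reduced $g$ put $x_t=k_1\cdots k_t$ and $x_0=1$. We show by induction that $(x_0|x_{t+1})_{x_t}\le\theta+\delta$, the case $t=0$ being trivial. The inductive hypothesis and (c) give $(x_0|x_{t-1})_{x_t}\ge|k_t|-\theta-\delta>\theta+\delta$. The claim then follows from
$$\theta\ge(x_{t-1}|x_{t+1})_{x_t}\ge\min\{(x_0|x_{t-1})_{x_t},(x_0|x_{t+1})_{x_t}\}-\delta.$$
Thus $|g|\ge\sum_t(|k_t|-2\theta-2\delta)\ge\frac12\sum_t|k_t|$. Since every $K_i$ is undistorted in $G$, so is $K$. Finitely generated subgroups of $K$ are undistorted in the free group $K$, and are therefore quasiconvex in $G$.

\smallskip
\textit{Step 3: the cut $W$.} Define a graph $\Sigma$ with vertex set $\Omega$ and two kinds of edges:
\begin{itemize}
\item all midlines with ends in $\Omega$, except those in $K\cdot\fr(U)$;
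\item for each $g\in K$, an edge between any two elements of $g(F\cap U)$, and an edge between any two elements of $g(F\setminus U)$.
\end{itemize}
This graph is locally finite, and $K$ acts on its vertices freely, with finitely many orbits. Let $W$ be the vertex set of the component containing $e_0$. The stabilizer of $W$ in $K$ has finitely many orbits in $W$. Hence it is finitely generated, and by Step 2 it is quasiconvex.

A midline of $\fr(W)$ has its ends in $\Omega$ and is not an edge of $\Sigma$, so it lies in $g\fr(U)$ for some $g\in K$. Every midline of $g\fr(U)$ joins $g(F\cap U)$ to $g(F\setminus U)$, and each of these two sets lies in a single component of $\Sigma$. So if one midline of $g\fr(U)$ is in $\fr(W)$, then all of them are. Thus $\fr(W)$ is a disjoint union of translates of $\fr(U)$, and $W$ is a cut.

\smallskip
\textit{Step 4: $W$ meets $\gamma$ once.} Let $\Omega_+$ be the union of $U$ and of all hypergraphs $gH_j$ such that $g=k_1\cdots k_s$ is reduced, $j\ne i_s$ and $k_1F_{i_1}\subset U$. By (b) and \eqref{E:pp} we have $\Omega_+\subset O$. We check that no edge of $\Sigma$ joins $\Omega_+$ to its complement.

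We have $\Omega_+\cap H_i=U\cap H_i$, and every other hypergraph is contained in $\Omega_+$ or disjoint from it. This deals with edges of the first kind, and with edges of the second kind for $g=1$.

Now let $g=k_1\cdots k_s$ be reduced. The set $k_1F_{i_1}$ spans a subtree of $H_{i_1}$ missing $F$. This subtree contains no midline of $\fr(U)$, so $k_1F_{i_1}$ is either contained in $U$ or disjoint from $U$. Each set $gF_j$ either equals $k_1F_{i_1}$ (when $s=1$ and $j=i_1$), or lies in a hypergraph whose expression from Step 2 begins with $k_1$. Hence $gF\subset\Omega_+$ if $k_1F_{i_1}\subset U$, and $gF\cap\Omega_+=\emptyset$ otherwise. This deals with the remaining edges.

Therefore $e_0\in W\subset\Omega_+\subset O$. As $O$ is closed, $\overline W\cap\overline\gamma=\{e_0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:crit}]
The cut $W$ of Proposition \ref{P:wall} divides the vertices of $\cay$ into two sides. Passing to a subgroup of index at most two, we get a quasiconvex subgroup $L$ which preserves each side and has finitely many orbits in $W$. Then $\Lambda(L)=\Lambda(W)$ contains neither $\xi_-$ nor $\xi_+$.

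Let $\xi\in\partial G\setminus\Lambda(L)$. Geodesics between vertices sufficiently close to $\xi$ avoid $W$, so all such vertices are on one side. This divides $\partial G\setminus\Lambda(L)$ into two $L$-invariant open sets. The geodesic $\gamma$ contains exactly one edge of $W$, so $\xi_-$ and $\xi_+$ lie in different sets. Finally, both ends of $\gamma$ eventually leave every bounded neighbourhood of $L$, and such a neighbourhood separates them once it contains $W$. So $L$ has codimension one, and Theorem \ref{T:BW} applies.
\end{proof}

\section{Property (T) above density $\frac38$}\label{S:T}

In this section we prove Theorem \ref{T:T}. Let $S$ be the set of the $N=2n$ \textit{letters} $a_i^{\pm1}$. Fix $d>\frac38$, choose $0<\tau\le\frac1{20}$ with $\frac32+2\tau<4d$, and put
$$D=N^{\frac12+2\tau},\qquad m=\frac{D^2}N=N^{4\tau},\qquad\ell=\lceil3/\tau\rceil.$$
Choose each cyclically reduced word of length $4$ independently with probability $D/N^3$. The expected number of chosen words is at most $ND=o(N^{4d})$, and given its size the chosen set is uniform. So it can be coupled with the square model at density $d$ in such a way that w.o.p. it is a subset of the relators. Property (T) passes to quotients, so it suffices to treat this binomial model. From now on $R$ and $G$ refer to it.

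\subsection{Corners and dominoes}

\begin{defi}
The \textit{$i$-th corner} of a relator $r=r_1r_2r_3r_4$ is the pair $(r_i^{-1},r_{i+1})$, with indices modulo $4$. Let $A_i$ be the $S\times S$ matrix whose entry $(s,t)$ is the number of relators with $i$-th corner $(s,t)$. For $X,Y\subset S$ let $A_i(X,Y)$ be the sum of its entries over $X\times Y$.
\end{defi}

\begin{defi}
Put $\alpha(r)=r_4^{-1}$ and $\omega(r)=r_2$. A \textit{domino} is an ordered pair $(r,r')$ of distinct relators with $r_1=r_1'$. It \textit{starts} at $(\alpha(r),\alpha(r'))\in S^2$ and \textit{ends} at $(\omega(r),\omega(r'))\in S^2$. Let $T$ be the $S^2\times S^2$ matrix counting dominoes with a given start and end.
\end{defi}

Geometrically, a domino consists of two squares glued along an edge. Its start and end record the other two edges at each endpoint of the common edge. About $m$ dominoes start at each pair of letters, and the hypothesis $d>\frac38$ is what makes $m$ large. Below, $J$ denotes an all-ones matrix of the appropriate size, and norms of matrices are operator norms.

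\begin{lem}\label{L:random}
W.o.p. the following hold for $i=1,\dots,4$.
\begin{enumerate}
\item[(R1)] At most $5$ relators have two given letters in two given positions.
\item[(R2)] At most $2D$ relators have a given letter in a given position.
\item[(R3)] $A_i(X,Y)\le2\frac DN|X||Y|+3(|X|+|Y|)\log N$ for all $X,Y\subset S$.
\item[(R4)] $\|A_i-\frac DNJ\|\le\sqrt D\log N$.
\item[(R5)] $\|T-\frac m{N^2}J\|\le N^{-\tau}m$, and all row and column sums of $T$ differ from $m$ by at most $N^{-\tau}m$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $D/N\le N^{-2/5}$, (R1) fails with probability $O(N^2(D/N)^6)=o(1)$. Statement (R2) follows from the Chernoff bound. A binomial variable with mean at most $\mu$ exceeds $2\mu+t$ with probability at most $e^{-t}$. There are at most $N^{x+y}$ pairs $X,Y$ of sizes $x,y$, so (R3) fails with probability at most $4\sum_{x,y\ge1}N^{-2(x+y)}=o(1)$.

For the rest we use the matrix Bernstein inequality \cite[Theorem 1.6]{Tro12}. If $Z_k$ are independent centred $q\times q$ random matrices with $\|Z_k\|\le u$, and $\sum\mathbb EZ_kZ_k^*$ and $\sum\mathbb EZ_k^*Z_k$ have norms at most $v$, then
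$$\mathbb P\Big(\Big\|\sum Z_k\Big\|\ge t\Big)\le2q\exp\Big(-\frac{t^2/2}{v+ut/3}\Big).$$
Suppose that $M_k$ are independent matrices of size $q\le N^2$, with nonnegative entries and with row and column sums at most $\nu$. Suppose also that the row and column sums of $\sum\mathbb EM_k$ are at most $\mu$, where $\mu\ge\nu\log^2N$. The symmetric matrices $\sum\mathbb EM_kM_k^*$ and $\sum\mathbb EM_k^*M_k$ have row sums at most $\nu\mu$. So for $Z_k=M_k-\mathbb EM_k$ we can take $u=2\nu$ and $v=\nu\mu$, and w.o.p.
\begin{equation}\label{E:conc}
\Big\|\sum Z_k\Big\|\le\tfrac12\sqrt{\nu\mu}\,\log N.
\end{equation}
By the case $q=1$ and a union bound, w.o.p. the same estimate holds for the absolute values of all row and column sums of $\sum Z_k$.

The matrix $A_i$ is such a sum, with one term for each word, $\nu=1$ and $\mu=D$. The entries of $\mathbb EA_i$ are zero on the diagonal and $\frac DN(1+O(1/N))$ elsewhere. So $\|\mathbb EA_i-\frac DNJ\|=O(D/N)$, and (R4) follows.

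The entry of $\mathbb ET$ at $((s,s'),(t,t'))$ is $D^2/N^6$ times the number of triples $(x,y,y')$ for which $xtys^{-1}$ and $xt'y's'^{-1}$ are distinct cyclically reduced words. This number is $N^3-O(N^2)$. So every entry is $\frac m{N^2}(1-O(1/N))$, including those with $s=s'$ or $t=t'$.

Write $T=\sum_{x\in S}T_x$, where $T_x$ counts the dominoes with first letter $x$. These matrices are independent. Replace $T_x$ by zero if more than $\log N$ relators with first letter $x$ share a value of $\alpha$, or share a value of $\omega$. This happens with probability at most $2N(D/N)^{\log N}$, which decays faster than any power of $N$. So w.o.p. $T$ is unchanged, and the change in $\mathbb ET$ is negligible. Now \eqref{E:conc} applies with $\nu=\log^2N$ and $\mu=m$. Since $\sqrt m\log^2N=o(N^{-\tau}m)$, we obtain (R5).
\end{proof}

\subsection{Harmonic cocycles}

From now on we assume (R1)--(R5), and suppose that $G$ does not have Property (T). We will reach a contradiction for $N$ large in terms of $\tau$. All implied constants and lower bounds on $N$ depend only on $\tau$ and on the parameter $c$ appearing below.

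By Shalom's theorem \cite{Sha00}, a finitely generated group without Property (T) has an orthogonal representation $\pi$ on a real Hilbert space with nonzero reduced first cohomology. Choose a nonzero cocycle $b$, so that $b(gh)=b(g)+\pi(g)b(h)$, which is orthogonal to all coboundaries for the inner product $\sum_{s\in S}\langle b(s),b'(s)\rangle$. Since $\sum_s\langle b(s),\pi(s)v-v\rangle=-2\langle\sum_sb(s),v\rangle$, after rescaling we have
\begin{equation}\label{E:harm}
\sum_{s\in S}b(s)=0,\qquad\max_{s\in S}\|b(s)\|=1.
\end{equation}
Put $\kappa(s,t)=\langle b(s),b(t)\rangle$.

For a relator $r$ let $u_i=\pi(r_1\cdots r_{i-1})b(r_i)$. These are the sides of the image of the corresponding square, and $u_1+u_2+u_3+u_4=0$. The \textit{defect} of $r$ is
$$w_r=u_2+u_4=-(u_1+u_3).$$
It vanishes exactly when the image is a parallelogram. We have $\kappa(r_i^{-1},r_{i+1})=-\langle u_i,u_{i+1}\rangle$, so
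\begin{equation}\label{E:corner}
\|w_r\|^2=-\langle u_1+u_3,u_2+u_4\rangle=\sum_{i=1}^4\kappa(r_i^{-1},r_{i+1}).
\end{equation}
Also $w_r=\pi(r_1)b(\omega(r))-b(\alpha(r))$. Hence, for every domino $(r,r')$,
\begin{equation}\label{E:domino}
\big|\kappa(\alpha(r),\alpha(r'))-\kappa(\omega(r),\omega(r'))\big|\le\|w_r\|+\|w_{r'}\|.
\end{equation}

For $0<c\le1$ define
$$R_c=\{r\in R:\|w_r\|\ge c\},\qquad P_c=\{(s,t)\in S^2:\kappa(s,t)\ge c\}.$$
We first show that both sets are small.

\begin{lem}\label{L:avg}
For fixed $c$ we have $|R_c|=O(N\sqrt D\log N)$ and $|P_c|=o(N^2)$.
\end{lem}

\begin{proof}
By \eqref{E:harm} the values of $\kappa$ sum to zero. So \eqref{E:corner} and (R4) give
$$\sum_r\|w_r\|^2=\sum_{i=1}^4\sum_{s,t}\Big(A_i-\frac DNJ\Big)(s,t)\,\langle b(s),b(t)\rangle\le4N\sqrt D\log N.$$
This proves the first assertion. Next, square \eqref{E:domino} and sum over all dominoes, regarding $\kappa$ as a vector in $\ell^2(S^2)$. Using (R5) on the left and (R2) on the right we obtain
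$$(2-4N^{-\tau})\,m\|\kappa\|_2^2\le8D\sum_r\|w_r\|^2.$$
Thus $\|\kappa\|_2^2=O(N^2\log N/\sqrt D)=o(N^2)$.
\end{proof}

\subsection{From few defects to no defects}

By \eqref{E:domino}, a large value of $\kappa$ is passed on along dominoes, unless a relator with large defect stops it. It cannot spread to a positive proportion of all pairs, by Lemma \ref{L:avg}. The next lemma shows that stopping it requires many relators, except for pairs involving a small set of letters.

\begin{lem}\label{L:trap}
Fix $0<c\le1$, and put $\eta=c/(4\ell)$ and $\beta=|R_\eta|$. For large $N$ there is $Z\subset S$ such that
$$|Z|=O(\beta/D)\qquad\text{and}\qquad|P_c\cap(S\setminus Z)^2|\le\frac{\beta\log^2N}m.$$
\end{lem}

\begin{proof}
Starting from $Z_0=\emptyset$, define for $0\le j<\ell$
\begin{align*}
B_j&=R_\eta\cup\{r\in R:\omega(r)\in Z_j\},\\
Z_{j+1}&=\{s\in S:\alpha(r)=s\text{ for more than }D/100\text{ relators }r\in B_j\}.
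\end{align*}
Then $|B_j|\le\beta+2D|Z_j|$ by (R2), and $|Z_{j+1}|\le100|B_j|/D$. As $\ell$ is fixed, $|B_j|=O(\beta)$ and $|Z_j|=O(\beta/D)$. We take $Z=Z_\ell$. For $0\le j\le\ell$ put
$$V_j=P_{c-2(\ell-j)\eta}\cap(S\setminus Z_j)^2.$$
We have to bound $|V_\ell|$. Each $V_j$ is symmetric and contained in $P_{c/2}$. By \eqref{E:domino}, a domino which starts in $V_{j+1}$ and has neither relator in $B_j$ ends in $V_j$. We claim that
\begin{equation}\label{E:grow}
|V_{j+1}|>\frac{\beta\log^2N}m\quad\Longrightarrow\quad|V_j|\ge N^\tau|V_{j+1}|.
\end{equation}
This suffices. If the required bound failed, then $V_\ell$ would be nonempty, and $\ell$ applications of \eqref{E:grow} would give $|V_0|\ge N^{\tau\ell}>N^2$.

To prove \eqref{E:grow}, write $V=V_{j+1}$. For $s\notin Z_{j+1}$ let
$$X_s=\{r_1:r\in B_j,\ \alpha(r)=s\},\qquad Y_s=\{s':(s,s')\in V\}.$$
Then $|X_s|\le D/100$, $\sum_s|X_s|\le|B_j|$ and $\sum_s|Y_s|=|V|$. Consider a domino $(r,r')$ starting in $V$, with $r\in B_j$ and $\alpha(r)=s$. The fourth corner of $r'$ lies in $Y_s\times X_s$. Given $s$ and $r'$, there are at most $5$ choices of $r$ by (R1). By (R3), the number of dominoes starting in $V$ with $r\in B_j$ is therefore at most
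$$5\sum_{s\notin Z_{j+1}}A_4(Y_s,X_s)\le\frac{m|V|}{10}+15(|B_j|+|V|)\log N\le\frac{m|V|}5.$$
The last step uses $|B_j|=O(\beta)$, the hypothesis of \eqref{E:grow}, and $\log N=o(m)$. By symmetry the same bound holds for dominoes with $r'\in B_j$.

By (R5) at least $\frac9{10}m|V|$ dominoes start in $V$, so at least $\frac12m|V|$ of them end in $V_j$. The norm estimate in (R5) now gives
$$\frac{m|V|}2\le\frac{m|V||V_j|}{N^2}+N^{-\tau}m\sqrt{|V||V_j|}.$$
By Lemma \ref{L:avg} we have $|V_j|\le N^2/4$. Hence $|V_j|\ge N^{2\tau}|V|/16\ge N^\tau|V|$.
\end{proof}

Conversely, by \eqref{E:corner} a relator with large defect produces a large value of $\kappa$. Combining the two facts gives the main estimate.

\begin{prop}\label{P:shrink}
Fix $0<c\le1$ and put $\eta=c^4/(128\ell)$. For large $N$ we have $|R_c|\le N^{-\tau}|R_\eta|$.
\end{prop}

\begin{proof}
Put $c_1=c^2/4$ and $c_2=c_1^2/2$, so that $\eta=c_2/(4\ell)$. Let $\beta=|R_\eta|$, and let $Z$ be given by Lemma \ref{L:trap} applied to $c_2$. Form a simple graph on $S$ by joining $s$ and $t$ whenever $(s,t)\in P_{c_1}$ is a corner of a relator. There are no loops, since relators are cyclically reduced. By (R2) all degrees are at most $16D$.

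By \eqref{E:corner} each relator in $R_c$ gives an edge of this graph, and by (R1) each edge comes from at most $40$ relators. So it suffices to count the edges, which are of three types.

\smallskip
\textit{Edges with no end in $Z$.} Since $P_{c_1}\subset P_{c_2}$, there are at most $\beta\log^2N/m$ of them.

\smallskip
\textit{Edges with both ends in $Z$.} By (R3) and Lemma \ref{L:avg} their number is at most
$$\sum_iA_i(Z,Z)=O\Big(\frac{\beta^2}{ND}+\frac{\beta\log N}D\Big)=O\Big(\frac{\beta\log N}{\sqrt D}\Big).$$

\smallskip
\textit{Edges with one end in $Z$.} For $z\in Z$ let $I_z$ be the set of its neighbours outside $Z$. As $\|b(z)\|\le1$,
$$\sum_{s,s'\in I_z}\kappa(s,s')=\Big\|\sum_{s\in I_z}b(s)\Big\|^2\ge\Big(\sum_{s\in I_z}\kappa(s,z)\Big)^2\ge2c_2|I_z|^2.$$
Since $\kappa\le1$, at least $c_2|I_z|^2$ pairs in $I_z^2$ belong to $P_{c_2}$. A given pair lies in $I_z^2$ for at most $16D$ letters $z$. Hence $c_2\sum_z|I_z|^2\le16D\beta\log^2N/m$. By the Cauchy--Schwarz inequality, the number of edges of this type is
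$$\sum_{z\in Z}|I_z|\le\Big(|Z|\sum_{z\in Z}|I_z|^2\Big)^{1/2}=O\Big(\frac{\beta\log N}{\sqrt m}\Big).$$

Since $m\le D$, altogether $|R_c|=O(\beta N^{-2\tau}\log N)$. For large $N$ this is at most $N^{-\tau}\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:T}]
Put $\eta_0=1/(4\ell)$ and $\eta_{j+1}=\eta_j^4/(128\ell)$. The numbers $\eta_0,\dots,\eta_\ell$ depend only on $\tau$. For large $N$, applying Proposition \ref{P:shrink} $\ell$ times and then (R2), we get
$$|R_{\eta_0}|\le N^{-\tau\ell}|R_{\eta_\ell}|\le N^{-3}\cdot2ND<1.$$
So $R_{\eta_0}$ is empty. Lemma \ref{L:trap} with $c=1$ now has $\beta=0$, and gives $Z=\emptyset$ and $P_1=\emptyset$. But by \eqref{E:harm} some letter $s$ satisfies $\kappa(s,s)=1$. This contradiction shows that for large $N$ conditions (R1)--(R5) imply Property (T). They hold w.o.p. by Lemma \ref{L:random}.
\end{proof}

\end{document}
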